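\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\diag}{\operatorname{diag}}

\title{Hyperbolic chaos at the onset of rotating Rayleigh--B\'enard convection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
K\"uppers and Lortz predicted in 1969 that a rapidly rotating fluid layer heated from below passes
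from rest directly to irregular motion. Carrying the center manifold reduction of the Boussinesq
equations to fifth order, we prove this for stress-free plates and a square periodic cell, for all but
at most four Prandtl numbers $\Pra\ge1$ and all sufficiently large Taylor numbers. For every Rayleigh
number slightly above critical, all small steady states are unstable and there is, modulo translations,
a uniformly hyperbolic Smale--Williams attractor. In the small-amplitude limit it captures almost every
initial amplitude.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How a fluid passes from rest to chaotic motion is a central question of hydrodynamic stability theory.
Ruelle and Takens \cite{RT} proposed that a strange attractor appears after a short sequence of
bifurcations. Two years earlier, K\"uppers and Lortz \cite{KL} had found a setting in which the very first
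bifurcation seems to be enough. For a layer heated from below and rotating fast enough about the
vertical, their formal expansions showed that convection rolls are unstable from the moment they appear,
each being displaced by rolls of another orientation. Finding no stable steady flow, they predicted a
direct transition to turbulence. The instability has since been studied extensively
\cite{Kup,GKS,CK,PPS,CM}, and irregular motion close to onset is seen in experiments \cite{HEA}.

Instability of steady flows does not, however, imply chaos. The standard model of the transition, due to
Busse and Heikes \cite{BH}, couples three roll orientations. Its attractor is a heteroclinic cycle
\cite{ML,GH}, along which solutions slow down indefinitely. Sustained irregular motion has been obtained
from this model by adding noise \cite{BH} or, numerically, by allowing spatial modulation \cite{TC}.
To our knowledge it has remained open whether the deterministic fluid equations are chaotic at onset in
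the K\"uppers--Lortz regime, in any domain.

In this paper we show that they are, and that {\it the first bifurcation leads from rest to a uniformly
hyperbolic strange attractor}. We study the Boussinesq equations
\begin{equation}\label{bous}
\begin{aligned}
\eta(\partial_tu+u\cdot\nabla u)&=-\nabla\pi+\Delta u+R\theta\hat z-\tau\hat z\times u,\qquad \nabla\cdot u=0,\\
\partial_t\theta+u\cdot\nabla\theta&=\Delta\theta+w,
\end{aligned}
\end{equation}
for the velocity $u=(u_h,w)$ and the deviation $\theta$ from the conductive temperature, with pressure $\pi$.
The domain is $(x,z)\in(\R/L\ZZ)^2\times(0,\pi)$, and the plates are isothermal and stress-free:
$\theta=w=0$ and $\partial_zu_h=0$ there. The Prandtl, Rayleigh and Taylor numbers are $\Pra=1/\eta$,
$\pi^4R$ and $\pi^4\tau^2$. We assume $0<\eta\le1$ and $\tau>0$, and impose the invariant condition
$\int u_h=0$. The phase space $X$ is the domain of the power $7/8$ of the Stokes--Laplace operator, on which
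\eqref{bous} defines a smooth local semiflow \cite{He}. We regard $\eta,\tau,L$ as fixed and $R$ as the
bifurcation parameter.

\subsection{Onset of convection and the periodic cell}
Define $\kappa>1/2$, $N$, $s>0$ and $R_c$ by
\begin{equation}\label{param}
N=1+\kappa,\qquad s^2=2\kappa-1,\qquad \tau=sN,\qquad R_c=3N^2 .
\end{equation}
The state of rest loses stability at $R=R_c$, to steady modes of horizontal wave number $\sqrt\kappa$
\cite{Ch}. Rapid rotation means large $\kappa$. We take $L=2\pi\sqrt{5/\kappa}$, so that the side of the
cell is $\sqrt5$ critical wavelengths. In units of $\sqrt{\kappa/5}$, the critical wave vectors are then
$\pm k_1,\dots,\pm k_4$, where
\begin{equation}\label{ks}
k_1=(2,1),\qquad k_2=(1,2),\qquad k_3=(-1,2),\qquad k_4=(-2,1).
\end{equation}
The critical eigenspace is thus $\C^4$. We write $\Pi:X\to\C^4$ for the spectral projection onto it.

\subsection{The amplitude equations}
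The vectors \eqref{ks} satisfy $k_1=2k_2-2k_3+k_4$. After rescaling, the equation for the first of the four
amplitudes therefore has the form
\[
\dot A_1=A_1\Big(1-\sum_lG_{1l}|A_l|^2\Big)+\delta\beta A_2^2\bar A_3^2A_4+\cdots,
\qquad \delta\asymp R-R_c .
\]
For large $\tau$ the cubic truncation has an attracting heteroclinic cycle $1\to2\to3\to4\to1$ of rolls,
and it leaves all phases constant. But the truncation does not stay valid. During a long stay near roll
$2$, the amplitude $A_1$ falls below the level at which it is forced by the quintic term. It then forgets
its phase and restarts with the phase of that term. Half a cycle later the same happens to $A_3$. This
stops the slowing down, and each restart doubles a translation-invariant combination of the phases.

\subsection{Hyperbolic attractors}
Recall that a compact invariant set of a flow is {\it uniformly hyperbolic} if the tangent bundle over it
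splits continuously and invariantly into the flow direction, an exponentially contracted bundle and an
exponentially expanded bundle. The {\it Smale--Williams solenoid of degree $d$}, $|d|\ge2$, is the shift on
the space of sequences $(\chi_n)_{n\in\ZZ}$ in $\R/2\pi\ZZ$ with $\chi_{n+1}=d\chi_n$. It is transitive, has
dense periodic points, and has entropy $\log|d|$; see \cite[Chapter 17]{KH}. The group $\TT^2$ of horizontal
translations gives \eqref{bous} two neutral directions, so hyperbolicity is meant modulo translations.

\subsection{Main results}
There is a set $\mathcal E\subset[1,\infty)$ with at most four elements, and for each
$\Pra\in[1,\infty)\setminus\mathcal E$ a number $\tau_0(\Pra)$, such that the following three theorems hold
for every fixed $\tau>\tau_0(\Pra)$. The first confirms the instability found in \cite{KL}.

\begin{theorem}[Instability]\label{t:unst}
There are $R_1>R_c$ and a neighborhood of $0$ in $X$ such that, for $R_c<R<R_1$, the linearization of
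\eqref{bous} about any steady state in this neighborhood has an eigenvalue with positive real part.
\end{theorem}

\begin{proof}
See Section \ref{s:red}.
\end{proof}

The second, which is our main result, identifies the state that bifurcates.

\begin{theorem}[Strange attractor]\label{t:attr}
There is $R_1>R_c$ such that, for every $R\in(R_c,R_1)$, \eqref{bous} has a compact, invariant,
translation-invariant and asymptotically stable set $\cA_R\subset X$ with the following properties.
\begin{enumerate}
\item[(i)] $\cA_R$ lies in an exponentially attracting eight-dimensional invariant manifold, and
$\|U\|_X\asymp(R-R_c)^{1/2}$ on $\cA_R$.
\item[(ii)] Translations act freely on $\cA_R$. The set $\cA_R/\TT^2$ is a uniformly hyperbolic attractor of
the flow on this manifold modulo translations, with one-dimensional unstable bundle.
\item[(iii)] $\cA_R/\TT^2$ has a cross-section whose first return map is topologically conjugate to the
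Smale--Williams solenoid of degree $-4$. For some $C_*>0$, all return times are
$(C_*+o(1))\,|\log(R-R_c)|/(R-R_c)$ as $R\downarrow R_c$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Section \ref{s:attr}.
\end{proof}

In particular, the quotient attractor is structurally stable, has positive entropy, and carries a
Sinai--Ruelle--Bowen measure \cite{BR,KH}. The third theorem says that it is the typical outcome of the
instability.

\begin{theorem}[Selection]\label{t:sel}
There is an open set $\cO\subset\C^4$ of full Lebesgue measure with the following property. If $V\in X$ and
$\Pi V\in\cO$, then for all sufficiently small $R-R_c>0$ the solution of \eqref{bous} with initial value
$(R-R_c)^{1/2}V$ is global and converges to $\cA_R$. The smallness required is uniform when $V$ is bounded and
$\Pi V$ lies in a compact subset of $\cO$.
\end{theorem}

\begin{proof}
See Section \ref{s:sel}.
\end{proof}

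\subsection{Discussion and open problems}
The idea of producing a solenoid by passing a doubled phase between alternately excited modes is due to
Kuznetsov \cite{Kuz}. Kuznetsov and Pikovsky \cite{KP} combined it with a heteroclinic cycle, and their
oscillator models are the closest precedent for our mechanism; see also \cite{KKP} for a periodically
modulated pattern-forming model. In those papers the equations are designed to multiply the phase, and
hyperbolicity is examined numerically. Here the coupling is dictated by \eqref{bous} and vanishes at onset.
Resonant terms on the lattice \eqref{ks} appear in the study of steady planforms by Dionne, Silber and
Skeldon \cite{DiSS}. Guckenheimer and Worfolk \cite{GW} observed that a symmetric equilibrium can bifurcate
directly to chaos. For rotating convection in square cells, noise-driven irregularity was seen numerically
in \cite{DeSS}, and chaos in the normal form for oscillatory onset at low Prandtl number in \cite{D}.

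Two rigorous results on chaos in fluids are particularly relevant. Vakulenko \cite{Va} realized all
hyperbolic dynamics in the Boussinesq equations, by adjusting an inhomogeneous heat source, the gravity
field and other data. Cadiot \cite{Ca} gave a computer-assisted proof of a homoclinic tangle in Kolmogorov
flow. Theorems \ref{t:attr} and \ref{t:sel} concern an attractor of the unmodified equations, on a whole
interval of Rayleigh numbers beginning at the first instability. No tuning is involved: the proofs use only
Lemma \ref{l:lin}, the strict inequalities \eqref{H} and $\beta\ne0$. These persist under small changes of
$(\eta,\tau,L)$, with $R_c$ replaced by the threshold of the perturbed cell.

Several questions remain. We do not compute $\tau_0$. We expect $\mathcal E$ to be empty, but do not prove
it; Theorem \ref{t:unst} does not need this exclusion. For no-slip plates, the conditions \eqref{H} and
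$\beta\neq0$ would have to be checked again. Finally, the chaos found here is temporal. The spatiotemporal
chaos observed in wide containers is beyond our method, as is the small-angle instability of \cite{PPS,CM},
which does not fit into our cell.

\section{Reduction to amplitude equations}\label{s:red}

In this section we derive the amplitude equations, compute their cubic terms, and prove Theorem
\ref{t:unst}. With $U=(u,\theta)$, and the Leray projection understood, \eqref{bous} reads
\begin{equation}\label{abs}
\cM\partial_tU=\cL U+(R-R_c)(\theta\hat z,0)-Q(U,U).
\end{equation}
Here $\cM=\diag(\eta,1)$, $Q(U,U')=(\eta\,u\cdot\nabla u',\,u\cdot\nabla\theta')$, and $\cL$ does not depend on
$\eta$. Let $\langle U,U'\rangle$ be twice the spatial mean of $\bar u\cdot u'+R_c\bar\theta\theta'$. The
adjoint of $\cL$ is then obtained by changing the sign of $\tau$. For horizontal vectors we write
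$q^\perp=(-q_2,q_1)$ and $q\wedge p=q^\perp\cdot p$.

\subsection{The linear problem}
For $q\ne0$ and $n\ge1$ put $\theta_{q,n}=e^{iq\cdot x}\sin nz$ and
\begin{equation}\label{FZD}
K=|q|^2+n^2,\qquad F=\frac{R_cK}{K^3+n^2\tau^2},\qquad Z=\frac{R_c\tau}{K^3+n^2\tau^2},\qquad D=K-F|q|^2 .
\end{equation}
The steady linear momentum equation with temperature $\theta_{q,n}$ is solved by
\begin{equation}\label{v}
v_{q,n}=e^{iq\cdot x}\big(in(Fq-Zq^\perp)\cos nz,\ F|q|^2\sin nz\big),
\end{equation}
so that $\cL(v_{q,n},\theta_{q,n})=(0,-D\theta_{q,n})$. For $n=1$ and $|q|^2=y\kappa$, \eqref{param} gives
\begin{equation}\label{factor}
\frac{(K^3+\tau^2)D}{K}=K^3+\tau^2-R_c|q|^2=\kappa^2(y-1)^2\big((y+2)\kappa+3\big).
\end{equation}
For $n=1$ and $|k|^2=\kappa$ we have $F=N/\kappa$ and $Z=sN/\kappa$. Set $E_k=(v_{k,1},\theta_{k,1})$, and let
$E_k^*$ be the same field with $s$ replaced by $-s$. Then
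$m_0:=\langle E_k^*,\cM E_k\rangle=N^2\big(3+\eta(2-\kappa)/\kappa\big)>0$.

\begin{lemma}\label{l:lin}
The operator $\cM^{-1}\cL$ has a semisimple eigenvalue $0$, with eigenfunctions $E_{\pm k_j}$. The rest of
its spectrum lies in a half-plane $\Re\lambda\le-c<0$. For $0<R<R_c$ the state of rest is linearly stable.
\end{lemma}

\begin{proof}
This is classical \cite{Ch}. The operator is sectorial with compact resolvent, and it splits into Fourier
blocks $(q,n)$. Blocks with $q=0$ or $n=0$ are damped. In the others the eigenvalues are $K\lambda$, where
\[
\eta^2\lambda^3+(\eta^2+2\eta)\lambda^2+\big(d_0+2\eta+(1-\eta)R|q|^2K^{-3}\big)\lambda+d_0=0,\qquad
d_0=\frac{K^3+n^2\tau^2-R|q|^2}{K^3}.
\]
The numerator of $d_0$ increases with $n$. So for $R\le R_c$, \eqref{factor} gives $d_0\ge0$, with equality
only if $R=R_c$, $n=1$ and $|q|^2=\kappa$. The Routh--Hurwitz criterion completes the proof.
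\end{proof}

\subsection{The center manifold}
We use the equivariant center manifold theorem in the following form \cite[Chapter 6]{He},
\cite[Chapter 2]{HI}. Cut off the nonlinearity outside a small neighborhood of $0$. For $R$ near $R_c$ there
is an invariant graph over the critical space
\[
\Big\{\sum_{j=1}^4a_jE_{k_j}+\text{c.c.}:\ a\in\C^4\Big\}.
\]
It is of class $C^9$ in $(a,R)$, tangent to the critical space at $(0,R_c)$, and invariant under the
symmetries, and it contains all small steady states. For every small solution $U$ there is a solution
$\tilde U$ on the graph with
\begin{equation}\label{phase}
\|U(t)-\tilde U(t)\|_X\le Ce^{-ct}\operatorname{dist}\big(U(0),\text{graph}\big),\qquad t\ge0,
\end{equation}
where $C,c>0$ do not depend on $R$.

Translations act by $a_j\mapsto e^{ik_j\cdot x_0}a_j$, and rotation by $-\pi/2$ acts by
\[
\cR(a_1,a_2,a_3,a_4)=(a_3,a_4,\bar a_1,\bar a_2).
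\]
The reduced vector field is odd, because translation by $(L/2,L/2)$ acts as $-1$. Its Taylor coefficients are
real, because $\cR^2$ is complex conjugation. Its linear part is a scalar
$\delta=N(R-R_c)/m_0+O((R-R_c)^2)$.

A monomial can occur in $\dot a_1$ only if its wave vector is $k_1$. Four vectors on a circle with sum zero
form two antipodal pairs, so the cubic monomials are $a_1|a_l|^2$. At $R=R_c$ we write their coefficients as
$-g_0G_{1l}/m_0$, with $G_{11}=1$; we show below that $g_0>0$. Next, the integer solutions of
$n_2k_2+n_3k_3+n_4k_4=k_1$ are $(2,-2,1)+\ZZ(3,-5,4)$. Hence the only allowed monomial of degree at most five
that contains neither $a_1$ nor $\bar a_1$ is
\[
P(a)=a_2^2\bar a_3^2a_4 .
\]
For $R>R_c$, put $a=(\delta m_0/g_0)^{1/2}A$ and use $\delta t$ as the new time. This gives
\begin{equation}\label{amp}
\dot A_j=\sigma_j(A)A_j+\delta f_j(A)+O(\delta^2),\qquad \sigma_j(A)=1-\sum_lG_{jl}|A_l|^2 ,
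\end{equation}
with the remainder estimated in $C^1$ on bounded sets. The $f_j$ are polynomials, and
\begin{equation}\label{f13}
f_1\equiv\beta A_2^2\bar A_3^2A_4\pmod{A_1,\bar A_1},\qquad
f_3\equiv\beta A_1^2\bar A_2A_4^2\pmod{A_3,\bar A_3},
\end{equation}
with $\beta\in\R$. We call \eqref{amp} with $\delta=0$ the {\it cubic system}. Its equilibria with $|A_l|=1$
and all other amplitudes zero are called {\it roll $l$}. The growth rate of $A_j$ at roll $l\ne j$ is
$\gamma_{jl}=1-G_{jl}$, and we put $\Gamma=(\gamma_{jl})$, with $\gamma_{ll}=0$.

\subsection{The cubic coefficients}
Formulas of this kind go back to \cite{Ve,KL,Kup}. We derive them because we need the signs of terms that
are small when $\tau$ is large.

Let $|k|^2=|l|^2=\kappa$, and let $\varphi$ be the angle from $k$ to $l$. Put $c=\cos\varphi$,
$S=\sin\varphi$ and $q=k+l$, so that $|q|^2=2\kappa(1+c)$ and $S(l-k)=(1-c)q^\perp$. From \eqref{v}, modulo a
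pressure gradient,
\[
Q(E_k,E_l)+Q(E_l,E_k)=e^{iq\cdot x}\Big(\frac{i\eta N^2s}{\kappa}\,q^\perp+\eta R_c(1-c)\sin2z\,\hat z,\ \
N(1-c)\sin2z\Big).
\]
The second-order corrector $U_{kl}$ is $\cL^{-1}$ of this field. If $q=0$, it equals
$(0,-\frac N2\sin2z)$, and it contributes $R_cN^2/2$ to each cubic coefficient. If $q\ne0$, let $K,F,Z,D$ be as in
\eqref{FZD} with $n=2$, and put $W=F|q|^2$. Then $U_{kl}=(u_0+Yv_{q,2},\Theta\theta_{q,2})$, where
\[
u_0=-\frac{i\eta N^2s}{\kappa|q|^2}\,q^\perp e^{iq\cdot x},\qquad
Y=-\frac{(1-c)(N+\eta K)}D,\qquad \Theta=-\frac{(1-c)(N+\eta W)}D .
\]
Define $h(\varphi)=\langle E_k^*,Q(E_{-l},U_{kl})+Q(U_{kl},E_{-l})\rangle$. The solvability condition at third
order gives
\begin{equation}\label{g}
g_0=\tfrac12R_cN^2+\tfrac12h(0),\qquad
g_0G_{jl}=\tfrac12R_cN^2+h(\varphi_{jl})+h(\varphi_{jl}+\pi)\quad(j\ne l),
\end{equation}
where $\varphi_{jl}$ is the angle from $k_j$ to $k_l$.

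To evaluate $h$, let $v$ be the velocity of $E_{-l}$ and $v^*$ the complex conjugate of the velocity of $E_k^*$.
Integration by parts gives $\int v^*\cdot(v\cdot\nabla u+u\cdot\nabla v)=\int u\cdot\mathcal V$, where
$\mathcal V=-v\cdot\nabla v^*+\sum_iv_i^*\nabla v_i$. With $\hat k=(k+sk^\perp)/\kappa$ and
$\vartheta=(c(1-s^2)+2sS)/\kappa$, the horizontal and vertical parts of $\mathcal V$ are
\begin{align*}
\mathcal V_h&=-\tfrac i2N^2e^{-iq\cdot x}\Big\{(1+c+sS)\hat k+(1-\vartheta)l
+\big[(c-1+sS)\hat k-(1+\vartheta)l\big]\cos2z\Big\},\\
\mathcal V_z&=\tfrac12N^2e^{-iq\cdot x}(\vartheta+c+sS)\sin2z .
\end{align*}
Now use $q\cdot\hat k=1+c+sS$, $q\wedge\hat k=s(1+c)-S$, $q\cdot l=\kappa(1+c)$ and $q\wedge l=\kappa S$. We
obtain $h=R_cI_\theta+\eta I_0+\eta YI_2$, where the three terms come from the temperature equation, from
$u=u_0$ and from $u=v_{q,2}$:
\begin{equation}\label{I}
\begin{aligned}
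I_\theta&=\tfrac12N\Theta(c-1+sS)+\kappa ZYS-\eta N^2sS/|q|^2,\\
I_0&=-\frac{\eta N^4s}{\kappa|q|^2}\Big\{2s(1+c)(2c-1)+S\big[(s^2-1)(1+2c)+\kappa\big]\Big\},\\
I_2&=\frac{N^2W}2\Big\{(1-c)\Big[\frac{\kappa-2}\kappa+\frac{4s^2N}{\kappa K}\Big]
+sS\Big[1+\frac{4c}{|q|^2}-\frac{2N\big(s^2(1+2c)+1-2c-\kappa\big)}{K|q|^2}\Big]\Big\}.
\end{aligned}
\end{equation}
In particular $g_0=\frac12N^4(3-\eta^2s^2/\kappa^2)$, which is positive because $s^2\le\kappa^2$.

By \eqref{g}, $\gamma_{jl}=\gamma(\alpha)$ depends only on the angle $\alpha$ from $k_l$ to $k_j$, modulo $\pi$.
The successive angles between $k_1,k_2,k_3,k_4,-k_1$ are $\alpha_1,\alpha_2,\alpha_1,\alpha_2$, where
$\cos\alpha_1=4/5$ and $\cos\alpha_2=3/5$. Hence there are five rates:
\begin{gather*}
e_1=\gamma_{21}=\gamma_{43}=\gamma(\alpha_1),\qquad e_2=\gamma_{32}=\gamma_{14}=\gamma(\alpha_2),\qquad
-b=\gamma_{j,j\pm2}=\gamma(\pi/2),\\
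-c_1=\gamma_{41}=\gamma_{23}=\gamma(-\alpha_2),\qquad -c_2=\gamma_{12}=\gamma_{34}=\gamma(-\alpha_1).
\end{gather*}

\begin{proposition}\label{p:cubic}
For $0<\eta\le1$ and all sufficiently large $\tau$,
\begin{equation}\label{H}
\begin{gathered}
0<e_1<c_2,\qquad 0<e_2<c_1,\qquad 0<b<\tfrac1{200}\min(e_1,e_2),\\
\lambda:=c_2/e_2>\tfrac43,\qquad \tfrac35<\mu:=c_1/e_1<\tfrac34 .
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Fix $y=2(1+c)\in(0,4)$ and put $\mathsf E=(4-y)/\big(2y(y^3-3y+8)\big)$. Up to relative errors $O(1/\kappa)$,
we have $s^2=2\kappa$, $K=y\kappa$, $g_0=\frac32\kappa^4$, and
\[
Z=\frac{3s}{y^3+8},\quad W=\frac{3y^2\kappa}{y^3+8},\quad
\Theta=-\mathsf E\,(y^3+8+3\eta y^2),\quad Y=-\mathsf E\,(y^3+8)(1+\eta y).
\]
Separate the parts of \eqref{I} that are odd and even in $S$. This gives
\[
h_{\rm odd}=-\tfrac32\kappa^3sS\big(\mathsf A(y)+O(\kappa^{-1})\big),\qquad
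h_{\rm even}=\tfrac32\kappa^3\big(\mathsf B(y)+\tfrac43\eta^2(1-2c)+O(\kappa^{-1})\big),
\]
where
\begin{align*}
\mathsf A(y)&=\mathsf E\,\big[y^3+14+\eta(4y^2+2y+6)+\eta^2y(y^2-4y+6)\big]
+\frac{2\eta}y+\frac{2\eta^2}3\Big(2-\frac1y\Big),\\
\mathsf B(y)&=\tfrac12(4-y)\,\mathsf E\,\big[y^3+8+\eta(2y^2-8y)-\eta^2y^2(y+8)\big].
\end{align*}
Insert this in \eqref{g}, with $\varphi_{jl}=-\alpha$ and $y_\pm=2\pm2\cos\alpha$. As $\kappa\to\infty$,
\begin{align*}
\frac\kappa{2s}\big(\gamma(\alpha)-\gamma(-\alpha)\big)&\to
\mathsf a(\alpha):=\sin\alpha\,\big(\mathsf A(y_-)-\mathsf A(y_+)\big),\\
-\frac\kappa2\big(\gamma(\alpha)+\gamma(-\alpha)\big)&\to
\mathsf b(\alpha):=\mathsf B(y_-)+\mathsf B(y_+)+\tfrac{10}3\eta^2 .
\end{align*}
At our three angles these are quadratic polynomials in $\eta$ with rational coefficients. In the following
table the decimals are correct to within $10^{-3}$.
\[
\begin{array}{c|c|c|c}
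\alpha&(y_-,y_+)&\mathsf a(\alpha)&\mathsf b(\alpha)\\ \hline
\alpha_1&(2/5,\,18/5)&5.486+5.544\eta-0.184\eta^2&9.530-3.399\eta+1.709\eta^2\\
\alpha_2&(4/5,\,16/5)&3.649+3.988\eta+0.185\eta^2&4.522-2.689\eta+0.201\eta^2\\
\pi/2&(2,\,2)&0&(24-12\eta-10\eta^2)/15
\end{array}
\]
For $0\le\eta\le1$, all three values of $\mathsf b$ are positive. This gives $e_1<c_2$, $e_2<c_1$ and
$0<b=O(1/\kappa)$. Moreover $\mathsf a(\alpha_2)>0$ and
$\frac43<\mathsf a(\alpha_1)/\mathsf a(\alpha_2)<\frac53$. The remaining inequalities follow, since
$e_1,c_2\sim\mathsf a(\alpha_1)s/\kappa$ and $e_2,c_1\sim\mathsf a(\alpha_2)s/\kappa$, with $s\to\infty$.
\end{proof}

From now on we assume \eqref{H}. Then $G_{jl}+G_{lj}>2$ for $j\ne l$. With $x_j=|A_j|^2$ and
$\|x\|=\sum x_j$, it follows that
\begin{equation}\label{cop}
x\cdot Gx\ge\|x\|^2,\quad\text{with equality only if at most one $x_j$ is nonzero.}
\end{equation}
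In the unscaled variables, \eqref{cop} gives $\frac d{dt}|a|^2\le2\delta|a|^2-c|a|^4$ near $0$, for some $c>0$.
Together with \eqref{phase}, this shows that small solutions stay small, so the cutoff plays no role.

\subsection{Instability of steady states}
The following trace argument is a nonsymmetric version of the one in \cite{SLB}.

\begin{proof}[Proof of Theorem \ref{t:unst}]
By the last inequality, small steady states correspond to equilibria of \eqref{amp} in a fixed bounded set. By
compactness and continuity of eigenvalues, it suffices to show that each equilibrium of the cubic system has an
eigenvalue with positive real part. The origin has the eigenvalue $1$, and each roll has the eigenvalue $e_1$ or
$e_2$.

For any other equilibrium, restrict $x$ and $G$ to the support of $x$. Then $Gx=(1,\dots,1)$, so
$\|x\|=x\cdot Gx>\|x\|^2$ and $\|x\|<1$. The linearization in the variables $x$ is $-2\diag(x)G$. It has trace
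$-2\|x\|$, and it has the eigenvalue $-2$ with eigenvector $x$. Its other eigenvalues thus have sum
$2-2\|x\|>0$.
\end{proof}

\section{The quintic coefficient}\label{s:quint}

In this section we show that $\beta\ne0$. A full fifth-order computation would be very long. Instead we
continue $\beta$ to complex values of $s$ and find a pole to which only one term contributes.

\begin{proposition}\label{p:beta}
For all but at most four values of $\eta\in(0,1]$, we have $\beta\ne0$ for all sufficiently large $\tau$.
\end{proposition}

\begin{proof}
{\it 1. The recursion.} The variables $a_2,\bar a_3,a_4$ of $P$ have wave vectors
$\mathbf a=(1,2)$, $\mathbf b=(1,-2)$, $\mathbf c=(-2,1)$, in the units of \eqref{ks}. The divisors of $P$ of
degrees two, three and four have the following wave vectors $q$ and values of $y=|q|^2/\kappa$:
\[
\begin{array}{c|ccccc}
q&2\mathbf a&2\mathbf b&\mathbf a+\mathbf b&\mathbf a+\mathbf c&\mathbf b+\mathbf c\\
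y&4&4&4/5&2&2/5\\ \hline
q&2\mathbf a+\mathbf b&\mathbf a+2\mathbf b&2\mathbf a+\mathbf c&2\mathbf b+\mathbf c&\mathbf a+\mathbf b+\mathbf c\\
y&13/5&13/5&5&9/5&1/5\\ \hline
q&2\mathbf a+2\mathbf b&2\mathbf a+\mathbf b+\mathbf c&\mathbf a+2\mathbf b+\mathbf c&&\\
y&16/5&2&2/5&&
\end{array}
\]
None has $y=0$ or $y=1$, so none occurs in the reduced vector field. Let $U_I$ be the coefficient of the
monomial $I$ in the Taylor expansion of the center manifold at $R=R_c$. For these divisors the time derivative
in \eqref{abs} contributes nothing, and we obtain the Lyapunov--Schmidt recursion
\begin{equation}\label{rec}
U_I=\cL^{-1}\sum_{I'I''=I}Q(U_{I'},U_{I''}),\qquad
\tilde\beta:=-\Big\langle E_{k_1}^*,\sum_{I'I''=P}Q(U_{I'},U_{I''})\Big\rangle .
\end{equation}
It starts from $E_{\mathbf a},E_{\mathbf b},E_{\mathbf c}$, and $\beta$ is a positive multiple of $\tilde\beta$.

Write the horizontal velocity of each Fourier block in the basis $q,q^\perp$. Scalar and wedge products of
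lattice vectors are integer multiples of $\kappa/5$. So by \eqref{param} every operation in \eqref{rec} is
rational in $s$. Each term of $\tilde\beta$ contains four factors $Q$, each affine in $\eta$. Hence
$\tilde\beta(s,\eta)$ is a polynomial of degree at most four in $\eta$, with coefficients rational in $s$.

We show below that $\tilde\beta(\cdot,0)\not\equiv0$. Granting this, choose $s_1$ at which all coefficients are
finite and $\tilde\beta(s_1,0)\ne0$. The polynomial $\tilde\beta(s_1,\cdot)$ has at most four roots. For any other
$\eta$, $\tilde\beta(\cdot,\eta)$ is a nonzero rational function. It has finitely many zeros, which proves the
proposition.

{\it 2. The interactions at $\eta=0$.} Now each $U_I$ is a combination of the modes
$(v_{q,n},\theta_{q,n})$, and $\cL^{-1}$ divides the temperature forcing by $-D$. Use subscripts on $F,Z,D$ for the
value of $n$. By \eqref{v}, the symmetrized interaction of the modes $(q,1)$ and $(p,1)$ forces the mode
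$(q+p,2)$ with coefficient
\[
T_1(q,p)=\tfrac12\big[F_1(q)(|q|^2-q\cdot p)+F_1(p)(|p|^2-q\cdot p)+(Z_1(q)-Z_1(p))\,q\wedge p\big].
\]
That of $(q,2)$ and $(p,1)$ forces the mode $(q+p,1)$ with coefficient
\[
T_2(q,p)=F_2(q)\big(q\cdot p+\tfrac12|q|^2\big)-F_1(p)\big(\tfrac12q\cdot p+|p|^2\big)
-\big(Z_2(q)+\tfrac12Z_1(p)\big)\,q\wedge p .
\]
Since $T_1(q,q)=0$, the correctors with wave vectors $2\mathbf a$ and $2\mathbf b$ vanish.

{\it 3. The pole.} Consider the point $s_0=i\sqrt{13/7}$, where
\[
\kappa=-\tfrac37,\qquad N=\tfrac47,\qquad R_c=\tfrac{48}{49},\qquad \tau^2=-\tfrac{208}{343}.
\]
For $n\ge2$ and $0<y\le5$ we have $K\ge n^2-\frac{15}7$. Hence $K^3+n^2\tau^2>0$, and $D>0$ because
$|q|^2=y\kappa<0$. The modes with $n=1$ that must be inverted are those of degree three. For them
$K=1-3y/7\ne0$, and $K^3+\tau^2\ne0$ because $208$ is not the cube of a rational number. So all the $F$ and $Z$
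are finite at $s_0$. By \eqref{factor}, the only $D$ that vanishes is $D_1(2\mathbf a+\mathbf c)$, for which $y=5$,
and its zero is simple.

By Step 2, the mode $(2\mathbf a+\mathbf c,1)$ can be produced only from $\mathbf a+\mathbf c$ and $\mathbf a$. It
can contribute to $\tilde\beta$ only through two successive interactions with $\mathbf b$. Therefore, up to terms
regular at $s_0$,
\[
\tilde\beta(s,0)=\frac{T_1(\mathbf a,\mathbf c)\;T_2(\mathbf a+\mathbf c,\mathbf a)\;
T_1(2\mathbf a+\mathbf c,\mathbf b)\;T_2(2\mathbf a+\mathbf b+\mathbf c,\mathbf b)}
{D_2(\mathbf a+\mathbf c)\;D_1(2\mathbf a+\mathbf c)\;D_2(2\mathbf a+\mathbf b+\mathbf c)} .
\]
The first factor of the numerator equals $N$, as $\mathbf a\cdot\mathbf c=0$. In each of the other three,
$q\wedge p=-\kappa\ne0$. At $s_0$ the $F$'s are real and the $Z$'s are purely imaginary, so it suffices to check
that the combinations of $Z$'s do not vanish. For the second and fourth factors $y=2$, and
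\[
Z_2+\tfrac12Z_1=\tau\big(\tfrac{14}{409}-\tfrac76\big)\ne0 .
\]
For the third, $Z_1(2\mathbf a+\mathbf c)-Z_1(\mathbf b)=\tau/(5\kappa)-\tau/\kappa\ne0$. Thus
$\tilde\beta(\cdot,0)$ has a pole at $s_0$, and so it is not identically zero.
\end{proof}

Propositions \ref{p:cubic} and \ref{p:beta} determine $\mathcal E$ and $\tau_0$. In the rest of the paper $\eta$ and
$\tau$ are fixed so that \eqref{H} holds and $\beta\ne0$. Constants may depend on them.

\section{Passage through half a cycle}\label{s:half}

In this section we follow solutions of \eqref{amp} past rolls $2$ and $3$, with estimates in $C^1$.

Consider first the cubic system in the invariant quadrant where $A_l,A_{l+1}>0$ and the other amplitudes
vanish. There
\[
\frac d{dt}\log\frac{A_{l+1}}{A_l}=\gamma_{l+1,l}A_l^2-\gamma_{l,l+1}A_{l+1}^2\ge c|A|^2 ,
\]
and $|A|$ stays between positive constants in forward time. So every solution converges to roll $l+1$, which
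is a hyperbolic sink in this plane. In particular, the unstable manifold of roll $l$ is a heteroclinic orbit
$l\to l+1$. It crosses the diagonal once, transversally. Let $r_*$ be the common value of the two amplitudes at
this crossing for $l=1$, or equivalently for $l=3$.

On the hypersurface $\Sigma=\{|A_1|=|A_2|>r_*/2\}$ we use the coordinates $\xi=(r,p,q,\phi_1,\dots,\phi_4)$
given by
\[
A=\big(re^{i\phi_1},\ re^{i\phi_2},\ e^{-p+i\phi_3},\ e^{-q+i\phi_4}\big).
\]
(From here on $p$ and $q$ are real numbers.) Let $\delta\ge0$, put $\Lambda=\log(1/\delta)$, and let $M$ be a large
constant. We call $\xi$ {\it admissible} if
\begin{equation}\label{adm}
|r-r_*|<\tfrac12r_*,\qquad M<\max(p,q)<\min(p,q)^2,\qquad p,q>0,
\end{equation}
and if, in the case $\delta>0$, also
\begin{equation}\label{adm2}
q<\tfrac1{10}p,\qquad p<\Lambda+\tfrac74q .
\end{equation}
Note that \eqref{adm2} implies $p<1.22\Lambda$. Put $m=\min(p,q)$. We write $O(\eps)$ for any quantity that is
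bounded, {\it together with its first derivatives in $\xi$}, by $Ce^{-m/C}$, where $C$ does not depend on $\xi$ or
$\delta$. Positive powers of $\delta$ are $O(\eps)$, and powers of $m$ are absorbed by $O(\eps)$.

\begin{proposition}\label{p:half}
For $M$ large there are smooth functions $C_0(r)$ and $K_0(r)>0$, and constants $C_1$ and $K_1>0$, all independent
of $\delta$, with the following property. Let $\xi$ be admissible and put
\[
\tilde q=q+(b/e_2)p+C_0(r).
\]
The solution of \eqref{amp} starting at $\xi$ leaves $\Sigma$ transversally. Without returning to $\Sigma$, it
first meets $\cR^{-1}\Sigma$, transversally, at a time $T=p/e_2+\tilde q/e_1+O(1)$. At that time
\begin{equation}\label{out}
\log A_j=\log r_*+i\phi_j+O(\eps)\quad(j=3,4),\qquad \log A_2=-\mu\tilde q-C_1+i\phi_2+O(\eps),
\end{equation}
and
\begin{equation}\label{out1}
e^{b\tilde q/e_1}A_1=K_0(r)e^{-\lambda p}e^{i\phi_1}+K_1\beta\delta e^{-\tilde q}e^{i(2\phi_2-2\phi_3+\phi_4)}
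+\big(e^{-\lambda p}+\delta e^{-\tilde q}\big)O(\eps).
\end{equation}
\end{proposition}

The first term in \eqref{out1} is what remains of the initial amplitude. The second is created by the
resonance.

\begin{proof}
{\it 1. An approximate solution.} We use the variables $Y=(A_1,\zeta_2,\zeta_3,\zeta_4)$, with
$\zeta_j=\log A_j$. In them \eqref{amp} reads
\[
\dot Y=f^0(Y)+f^\delta(Y),\qquad f^0=(\sigma_1A_1,\sigma_2,\sigma_3,\sigma_4).
\]
Let $X^1(t)$, $t\ge0$, be the solution of the cubic system starting at $(r,r,0,0)$. Let $X^2(t)$ and $X^3(t)$ be
the heteroclinic orbits $2\to3$ and $3\to4$, timed to cross the diagonal at $t=0$. Define
\[
\ell^i_j(t)=\log X^i_j(t)\quad\text{if }j\in\{i,i+1\},\qquad
\ell^i_j(t)=\int_0^t\sigma_j(X^i)\,dt'\quad\text{otherwise}.
\]
As $X^i$ tends to a roll $l$, forward or backward in time,
\begin{equation}\label{asym}
\ell^i_j(t)=\gamma_{jl}t+\text{const}+O(e^{-c|t|}).
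\end{equation}
The constant is zero for $j=l$. Since the rolls are hyperbolic in the relevant planes, \eqref{asym} may be
differentiated in $t$. For $i=1$ the constants are smooth in $r$, and it may be differentiated in $r$ too. Set
\begin{align*}
Y^1(t)&=\big(X^1_1e^{i\phi_1},\ \ell^1_2+i\phi_2,\ \ell^1_3-p+i\phi_3,\ \ell^1_4-q+i\phi_4\big)(t),\\
Y^2(t)&=\big(0,\ \ell^2_2+i\phi_2,\ \ell^2_3+i\phi_3,\ \ell^2_4-\tilde q+i\phi_4\big)(t-t_2),\\
Y^3(t)&=\big(0,\ \ell^3_2-\hat q+i\phi_2,\ \ell^3_3+i\phi_3,\ \ell^3_4+i\phi_4\big)(t-t_3).
\end{align*}
We choose $t_2,\tilde q,t_3,\hat q$ so that the linear asymptotes \eqref{asym} of consecutive pieces coincide.
Matching $\zeta_3$ and $\zeta_4$ at roll $2$, and then $\zeta_4$ and $\zeta_2$ at roll $3$, gives
\[
t_2=\frac p{e_2}+C(r),\qquad \tilde q=q+\frac b{e_2}p+C_0(r),\qquad
t_3-t_2=\frac{\tilde q}{e_1}+\text{const},\qquad \hat q=\mu\tilde q+C_1,
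\]
where $C(r)$ denotes a smooth function. Thus $t_2$ and $t_3-t_2$ lie between $cm$ and $Cm^2$. If $\delta>0$, then
\begin{equation}\label{qt}
q\le\tilde q\le0.11p\le0.14\Lambda .
\end{equation}
Glue the three pieces into a function $\hat Y$ on $[0,t_3+1]$, by a partition of unity in $t$ that switches on
unit intervals at $t_2/2$ and at $(t_2+t_3)/2$. The partition is held fixed when we differentiate in $\xi$. On the
overlaps, the pieces and their time derivatives differ by $O(\eps)$. Where $Y^i$ is used, its amplitudes outside
the plane of $X^i$ are $O(\eps)$. Hence
\[
\partial_t\hat Y-f^0(\hat Y)=O(\eps),\qquad \hat Y(0)=Y(0),\qquad |\partial_\xi\hat Y|\le C .
\]

{\it 2. The perturbation.} Let $\delta>0$. We claim that $|f^\delta|+|Df^\delta|\le Ce^{-m/C}$ in the tube
$|Y-\hat Y(t)|\le1$. The first component of $f^\delta$ is $O(\delta)$ in $C^1$. The others are
$(\delta f_j+O(\delta^2))/A_j$. For $j=2,4$ we have $|A_j|\ge ce^{-\tilde q}$, which gives the bound $C\delta^{1/2}$ by
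\eqref{qt}. For $j=3$ we have $|A_3|\ge ce^{-p}$, and \eqref{f13} gives the bound
\[
C\big(\delta+\delta^2e^p+\delta|A_4|^2/|A_3|\big)
\]
for this component and its derivatives. Here $\delta^2e^p\le\delta^{1/2}$. For $t\ge t_2$ the last term is $O(\delta)$,
since $|A_3|\ge c$. For $t\le t_2$ we have $|A_4|\le Ce^{-q}$, so the last term is at most
$Ce^{p-2q-\Lambda}\le Ce^{-q/4}$, by \eqref{adm2}. This proves the claim.

{\it 3. Comparison.} At roll $l\in\{2,3\}$ the Jacobian of $f^0$ is the real-linear map
\[
J_l:\ (A_1,\zeta)\mapsto\big(\gamma_{1l}A_1,\ (-2G_{jl}\Re\zeta_l)_{j=2,3,4}\big).
\]
Since $\gamma_{1l}<0$ and $G_{ll}=1$, the semigroup $e^{tJ_l}$, $t\ge0$, is bounded. On $[0,t_2]$ we have
\[
|Df^0(\hat Y)-J_2|\le C\big(e^{-ct}+e^{-c(t_2-t)}+e^{-m/C}\big),
\]
and the right side has bounded integral. The analogous estimate holds for $J_3$ on $[t_2,t_3+1]$. By Gronwall's
inequality, the forward propagator of $\dot v=Df^0(\hat Y)v$ is uniformly bounded on $[0,t_3+1]$.

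So $v=Y-\hat Y$ satisfies $\sup|v|\le Cm^2(e^{-m/C}+\sup|v|^2)$ as long as $|v|\le1$. By continuity,
$|v|\le Ce^{-m/C}$ on the whole interval, with a new $C$. The derivative $\partial_\xi v$ vanishes at $t=0$ and solves
the same linear equation with the forcing
\[
\big(Df^0(Y)-Df^0(\hat Y)+Df^\delta(Y)\big)(\partial_\xi\hat Y+\partial_\xi v)
-\partial_\xi\big(\partial_t\hat Y-f^0(\hat Y)\big).
\]
This is bounded by $Ce^{-m/C}(1+|\partial_\xi v|)$. Therefore $Y-\hat Y=O(\eps)$, and the equation gives
$|\partial_tv|\le Ce^{-m/C}$ as well.

Near $t=0$ the ratio $|A_2/A_1|$ increases strictly, and afterwards $|A_1|<r_*/2$. Likewise $|A_4|<r_*/2$ until a
bounded time before $t_3$, and from then on $|A_4/A_3|$ increases strictly. This proves the assertions about
crossings. The implicit function theorem gives $T=t_3+O(\eps)$, and \eqref{out} follows.

{\it 4. The first amplitude.} Put $\zeta_1(t)=\int_0^t\sigma_1(A)\,dt'$. By Step 3, $\zeta_1$ is given on the three
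pieces, up to $O(\eps)$, by
\[
\ell^1_1(t)-\log r,\qquad \ell^2_1(t-t_2)-d_1,\qquad \ell^3_1(t-t_3)-d_1-d_2 .
\]
Matching asymptotes gives $d_1=\lambda p+C(r)$ and $d_2=b\tilde q/e_1+\text{const}$. By \eqref{f13}, the function
$B=e^{-\zeta_1}A_1$ satisfies
\begin{equation}\label{Beq}
\dot B=\delta\beta e^{-\zeta_1}P(A)+e^{-\zeta_1}O(\delta^2)+\delta\big(h_1(A)B+h_2(A)\bar B\big),
\qquad B(0)=re^{i\phi_1},
\end{equation}
with polynomials $h_1,h_2$. Put $\varrho=\delta e^{d_1-\tilde q}$ and
$\mathsf w=\exp(2\ell^2_2+2\ell^2_3+\ell^2_4-\ell^2_1)$. By \eqref{asym} and \eqref{H}, the slope of $\log\mathsf w$ tends
to $2e_2-b+c_2>0$ at $-\infty$, and to $-2c_1+e_1+b<0$ at $+\infty$. So $\mathsf w>0$ decays exponentially in both
directions. On the middle piece,
\[
\delta e^{-\zeta_1}P(A)=\varrho\,e^{i(2\phi_2-2\phi_3+\phi_4)}\,\mathsf w(t-t_2)\,(1+O(\eps)).
\]
On all of $[0,t_3+1]$, the left side and its $\xi$-derivatives are bounded by $C\varrho\,\mathsf w(t-t_2)$. This is
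because each piece differs by $O(1)$ from the common asymptotes. The two outer pieces therefore contribute
$\varrho\,O(\eps)$ to the time integral.

The second term of \eqref{Beq} and its $\xi$-derivatives are bounded by
\[
C\delta^2e^{d_1+d_2}=C\varrho\,\delta e^{\tilde q+d_2}\le C\varrho\,\delta^{1/2},
\]
by \eqref{qt}. Gronwall's inequality now gives $|B|+|\partial_\xi B|\le C(1+\varrho)$, so the third term contributes
$(1+\varrho)O(\eps)$. For $|t-t_3|\le1$ we conclude that $|\dot B|\le C(1+\varrho)e^{-m/C}$ and
\[
B(t)=re^{i\phi_1}+\varrho\,\beta\,e^{i(2\phi_2-2\phi_3+\phi_4)}\int_\R\mathsf w\,dt'+(1+\varrho)O(\eps).
\]
Evaluate at $t=T$ and multiply by $e^{\zeta_1(T)}=e^{-d_1-d_2}(1+O(\eps))$. This gives \eqref{out1}.
\end{proof}

\section{The hyperbolic attractor}\label{s:attr}

In this section we prove Theorem \ref{t:attr}. Define the half-return map $H(\xi)=\cR A(T)\in\Sigma$, and use
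primes for its coordinates. Thus
\[
r'=|A_3(T)|,\qquad p'=-\log|A_1(T)|,\qquad q'=-\log|A_2(T)| .
\]
The vectors $k_2,k_3,k_4$ generate the dual lattice, so translations act freely where $A_2A_3A_4\ne0$. The integer
relations among $k_1,\dots,k_4$ have the basis $(1,-2,2,-1)$, $(-2,1,1,-2)$. Hence the phases modulo translations are
parametrized by
\[
\Phi=\phi_1-2\phi_2+2\phi_3-\phi_4,\qquad \Psi=-2\phi_1+\phi_2+\phi_3-2\phi_4 \qquad(\mathrm{mod}\ 2\pi).
\]
The map $H$ descends to the quotient. Let $\Phi_0=\arg\beta\in\{0,\pi\}$ and $\omega=1+b/e_1$.

The ratio of the second term of \eqref{out1} to the first is comparable in modulus to $e^{\Delta}$, where
\[
\Delta=\lambda p-\tilde q-\Lambda .
\]
At admissible points with $\Delta\ge\Lambda/10$ the first term can be absorbed in the error. The new phases are
then, up to $O(\eps)$,
\[
(\phi_1',\phi_2',\phi_3',\phi_4')=(\phi_3,\ \phi_4,\ -2\phi_2+2\phi_3-\phi_4-\Phi_0,\ -\phi_2).
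\]
So at such points, again up to $O(\eps)$, and with a constant $C_2$,
\begin{equation}\label{lim}
r'=r_*,\qquad p'=\Lambda+\omega\tilde q+C_2,\qquad q'=\mu\tilde q+C_1,\qquad \Phi'=2\Phi+\Psi,\qquad \Psi'=\Phi_0 .
\end{equation}
In particular,
\begin{equation}\label{contr}
\tilde q'=\rho\tilde q+(b/e_2)\Lambda+\text{const}+O(\eps),\qquad \rho:=\mu+\omega b/e_2<0.76 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:attr}]
{\it 1. A trapping region.} The $(r,p,q)$ part of \eqref{lim} has the fixed point $(r_*,p_*,q_*)$, with
\[
p_*=(1+\omega\nu)\Lambda+\text{const},\qquad q_*=\mu\nu\Lambda+\text{const},\qquad
\nu=\frac b{e_2(1-\rho)}\in\Big(0,\frac1{48}\Big).
\]
By \eqref{H}, $\omega<1.005<\frac74\mu$ and $\lambda>\frac43$. So for small $\delta$, a neighborhood of this point of
fixed size is admissible and has $\Delta\ge\Lambda/10$. On it $m\ge c\Lambda$.

For $\Psi$ near $\Phi_0$ introduce the coordinates
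\[
\psi=\Psi-\Phi_0\in\R,\qquad \chi=\Phi+\Phi_0+\tfrac12\psi\in\R/2\pi\ZZ,\qquad
\mathbf w=(r-r_*,\,p-p_*,\,q-q_*,\,\psi).
\]
Since $2\Phi_0\equiv0$, \eqref{lim} becomes
\begin{equation}\label{normal}
H(\chi,\mathbf w)=(2\chi,\,g(\mathbf w))+(H_1,H_2)(\chi,\mathbf w),\qquad \|(H_1,H_2)\|_{C^1}\le C\delta^c .
\end{equation}
The smooth map $g$ does not depend on $\delta$, it fixes $0$, and $Dg(0)$ has eigenvalues $0,0,0,\rho$. Choose a norm,
even in $\psi$, and a small closed ball $\mathbf B$ about $0$ on which $\|Dg\|\le0.9$. For small $\delta$, $H$ maps the
solid torus $\mathcal T=(\R/2\pi\ZZ)\times\mathbf B$ into its interior. It is a local diffeomorphism by transversality.
It is injective because the orbit segments in Proposition \ref{p:half} do not return to $\Sigma$.

{\it 2. The solenoid.} Let $\mathcal S=\bigcap_{n\ge0}H^n(\mathcal T)$. By \eqref{normal}, $DH$ strictly preserves and
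expands the cone $|d\mathbf w|\le|d\chi|$, and $DH^{-1}$ does the same for the cone $|d\chi|\le|d\mathbf w|$. By the cone
criterion \cite[Section 6.4]{KH}, $\mathcal S$ is a hyperbolic attractor with one-dimensional unstable bundle.

Let $(\chi_n)_{n\in\ZZ}$ satisfy $\chi_{n+1}=2\chi_n$. A sequence $(\chi_n+v_n,\mathbf w_n)$ with small $v_n$ is an
orbit of $H$ precisely when
\[
v_n=\tfrac12\big(v_{n+1}-H_1(\chi_n+v_n,\mathbf w_n)\big),\qquad
\mathbf w_{n+1}=g(\mathbf w_n)+H_2(\chi_n+v_n,\mathbf w_n).
\]
The right sides define a contraction, in the supremum norm, on sequences with $|v_n|\le\frac1{10}$ and
$\mathbf w_n\in\mathbf B$. So there is exactly one such orbit. Conversely, given an orbit in $\mathcal S$, the values of
$H_1$ are known. The first equation then determines a unique small sequence $(v_n)$, by a geometric series, and
hence determines $(\chi_n)$. The resulting map from $\mathcal S$ to the solenoid of degree $2$ is a continuous bijection
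of compact spaces. It conjugates $H$ to the shift.

The first return map to $\mathcal T$ is $\cR^{-2}H^2$. Complex conjugation $\cR^{-2}$ commutes with $H$ and acts by
$(\chi,\psi)\mapsto(-\chi,-\psi)$. By the uniqueness just proved, it corresponds to $(\chi_n)\mapsto(-\chi_n)$. The
return map thus corresponds to $(\chi_n)\mapsto(-\chi_{n+2})$. In terms of the sequence $((-1)^n\chi_{2n})$, this is
the solenoid of degree $-4$.

{\it 3. Conclusion.} Let $\cA_R$ be the union of all orbits on the center manifold through the points lying over
$\mathcal S$. Modulo translations it is the suspension of a hyperbolic attractor, which gives (ii). The return times are
$2\big((1+\omega\nu)/e_2+\nu/e_1\big)\Lambda+O(1)$ in the slow time, which gives (iii). On $\cA_R$ we have $|A|\asymp1$,
which gives (i). Finally, $\cA_R$ is asymptotically stable within the center manifold, and hence in $X$ by
\eqref{phase}.
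\end{proof}

\section{Selection of the attractor}\label{s:sel}

In this section we prove Theorem \ref{t:sel}. We first show that almost every solution of the cubic system
approaches the heteroclinic cycle. We then follow the solution of \eqref{amp} until the resonance takes over. The
passage to replicator variables and the use of their divergence are standard in game dynamics \cite{HS}.

\begin{lemma}\label{l:entry}
For almost every initial value in $\C^4$, the solution of the cubic system reaches, after a power of $\cR$ is applied,
a point of $\Sigma$ that satisfies \eqref{adm} and $\min(p,q)>M$. The iterates of any such point under $H$, with
$\delta=0$, are admissible and satisfy $p_n\to\infty$ and $\limsup q_n/p_n<1/10$.
\end{lemma}

\begin{proof}
Assume that all $x_j=|A_j|^2$ are positive. Put $y=x/\|x\|$ and $d(y)=-y\cdot\Gamma y$. By \eqref{cop}, $d\ge0$ on the
simplex, and $d$ vanishes only at the vertices. In the time $\int2\|x\|\,dt$, the cubic system becomes
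\[
y_j'=y_j\big((\Gamma y)_j+d(y)\big),\qquad \|x\|'=1-(1+d(y))\|x\| .
\]
Thus $\|x\|$ stays between positive constants, and the two times are comparable.

In the coordinates $u_j=\log(y_j/y_4)$, $j\le3$, the vector field is $(\Gamma y)_j-(\Gamma y)_4$, which is bounded. Since
$\partial y_l/\partial u_j=y_l(\delta_{lj}-y_j)$ and $\gamma_{jj}=0$, its divergence is $d(y)$. The image at time $n$ of a
bounded set $\mathcal U\subset\R^3$ lies in a ball of radius $Cn$. So Liouville's formula gives
\[
\int_{\mathcal U}\exp\Big(\int_0^nd(y(t))\,dt\Big)du\le Cn^3 .
\]
By Markov's inequality and the Borel--Cantelli lemma, almost every solution has $\int_0^nd(y)\,dt\le5\log n$ for all
large $n$.

Take such a solution, and fix small neighborhoods of the vertices. Up to time $n$ it spends a time $O(\log n)$ outside
the neighborhoods of half the size. Since its speed is bounded, it passes from a smaller neighborhood out of the larger
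one only $O(\log n)$ times. Hence it stays near one vertex $l$ throughout an interval of length at least $cn/\log n$.
After a bounded initial part of this interval, $\|x\|$ is close to $1$.

Near roll $l$ the amplitudes $A_{l-1}$ and $A_{l+2}$ decay exponentially, and $A_{l+1}$ grows exponentially from a value
at least $e^{-Cn}$. So the solution leaves before time $Cn$. In the variables $|A_j|$ the roll is a hyperbolic saddle.
After so long a stay, the solution therefore leaves at distance $o(1)$ from the unstable manifold, as $n\to\infty$. It
then crosses $|A_l|=|A_{l+1}|$ at distance $o(1)$ from the heteroclinic orbit, with
\[
cn/\log n\le-\log|A_j|\le Cn\qquad(j=l-1,\ l+2).
\]
If $l$ is even, the solution continues to roll $l+1$. It stays there for a time at least $c'n/\log n$, while $A_{l+2}$
grows. So we may assume that $l$ is odd and, after applying $\cR$ if necessary, that $l=1$. For large $n$ this proves the
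first assertion.

For $\delta=0$, Proposition \ref{p:half} gives $p'=\lambda p+b\tilde q/e_1+O(1)$ and $q'=\mu\tilde q+O(1)$. Both are
comparable to $p+q$. Moreover $p'\ge1.3p$ and $q'\le\frac34q+\frac1{200}p+O(1)$. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sel}]
{\it 1. Entry.} Let $\cO_0$ be the set of initial values with all $A_j\ne0$ and $\sin\Phi\sin\Psi\ne0$, for which the
first assertion of Lemma \ref{l:entry} holds. It has full measure, and it is open by transversality. Fix
$A^0\in\cO_0$, and let $3\iota>0$ be the distance from its pair of values $\{\Phi,\Psi\}$ to $\pi\ZZ$. The cubic flow
preserves the phases, and $\cR$ acts by $(\Phi,\Psi)\mapsto(\Psi,-\Phi)$. So this distance is preserved by both.

Increase $M$ as required below, depending on $\iota$. We apply the lemma and continuous dependence on a bounded time
interval. For small $\delta>0$, every solution of \eqref{amp} starting near $A^0$ then reaches, up to $\cR$, an admissible
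point $\xi_0$ at which $\Phi$ and $\Psi$ are at distance at least $2\iota$ from $\pi\ZZ$. Put $\xi_n=H^n(\xi_0)$.

{\it 2. Admissibility persists.} Let $\xi$ be admissible. Suppose that the two main terms in \eqref{out1} do not cancel,
in the sense that their sum has modulus at least $c(\iota)(e^{-\lambda p}+\delta e^{-\tilde q})$. Then
\begin{equation}\label{trop}
p'=\min(\lambda p,\ \Lambda+\tilde q)+b\tilde q/e_1+O(1),\qquad q'=\mu\tilde q+O(1).
\end{equation}
By \eqref{adm2} and \eqref{qt}, $\Lambda+\tilde q\ge p-\frac34q$. Hence $p'\ge0.9p$, while $q'<0.09p$. Also
$p'\le\Lambda+\omega\tilde q+O(1)<\Lambda+\frac74q'$. Both $p'$ and $q'$ are comparable to $p$. So $H(\xi)$ is admissible,
provided $p'>M$.

{\it 3. The resonance takes over.} As long as $\Delta_n\le-p_n/100$, the first term in \eqref{out1} dominates. Then
$p_{n+1}\ge1.3p_n$ and
\[
(\Phi_{n+1},\Psi_{n+1})=(\Psi_n,-\Phi_n)+O\big(e^{-\sqrt{p_n}/C}\big).
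\]
For large $M$ these errors have sum less than $\iota$. Since $p_n<1.22\Lambda$, there is a first $n$ with
$\Delta_n>-p_n/100$. At this step the angle between the two main terms of \eqref{out1} is $\Phi-\Phi_0$, evaluated at
$\xi_n$. It is at distance at least $\iota$ from $\pi\ZZ$, so the terms do not cancel. By \eqref{trop},
\[
p_{n+1}\ge\Lambda-p_n/100-O(1)\ge0.98\Lambda .
\]
At any admissible point with $p\ge0.98\Lambda$ we have $\Delta\ge(\frac43-0.11)p-\Lambda\ge\Lambda/10$. So the second term
dominates, and $p'\ge\Lambda$. By induction, all later iterates are admissible and obey \eqref{lim} and \eqref{contr}, with
errors that tend to zero uniformly as $\delta\to0$. Since $\rho<1$, they enter $\mathcal T$, and the solution converges to
the attractor. Note that the attractor is invariant under $\cR$, because $H(\mathcal S)=\mathcal S$. By a finite covering,
the smallness of $\delta$ is uniform on compact subsets of $\cO_0$.

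{\it 4. The full equations.} Let $U(0)=(R-R_c)^{1/2}V$, and let $\tilde U$ be as in \eqref{phase}. By the inequality
following \eqref{cop}, $\tilde U$ is $O(\delta^{1/2})$ for all $t\ge0$. Hence so is $U$, and
$\|U-\tilde U\|_X\le C\delta^{1/2}e^{-ct}$. Since $\Pi\cM^{-1}\cL=0$, equation \eqref{abs} gives
$|\partial_t\Pi(U-\tilde U)|\le C\delta e^{-ct}$. Integrating from $t=\infty$, we find
$\Pi\tilde U(0)=\Pi U(0)+O(\delta)$. The rescaled amplitude of $\tilde U(0)$ is therefore
$(g_0/N)^{1/2}\Pi V+O(\delta^{1/2})$. The theorem follows with $\cO=(N/g_0)^{1/2}\cO_0$.
\end{proof}

\end{document}
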